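\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,float}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Fractional Brunn--Minkowski inequalities]{Brunn--Minkowski inequalities\\ for fractional perimeters and Besov norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Brunn--Minkowski inequality for the fractional perimeter of convex bodies in $\R^n$, for every $s\in(0,1)$ and every anisotropy. Equality holds only for homothetic bodies. Corresponding inequalities hold for all translation invariant nonlocal perimeters, for anisotropic Besov norms with $q\le p$, and for the volumes of the associated Besov polar projection bodies. We also prove that the solution of the chord Minkowski problem of Lutwak--Xi--Yang--Zhang is unique up to translation for every index in $(0,n+2]$. The main tool is a concavity property of $\|\Delta_h\one_A\|_{L^1}$ that holds simultaneously for all increments $h$.
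\end{abstract}

\maketitle

\section{Introduction}

\subsection{Brunn--Minkowski inequalities and fractional norms: An overview}

Let $n\ge2$ and let $A,B\subset\R^n$ be convex bodies, that is, compact convex sets with nonempty interior. The Brunn--Minkowski inequality reads
\begin{equation}\label{BM}\tag{BM}
|A+B|^{\frac1n}\ge |A|^{\frac1n}+|B|^{\frac1n},
\end{equation}
with equality if and only if $A$ and $B$ are homothetic. The surface area $S$ satisfies the companion inequality
\begin{equation}\label{AF}\tag{AF}
S(A+B)^{\frac1{n-1}}\ge S(A)^{\frac1{n-1}}+S(B)^{\frac1{n-1}},
\end{equation}
which is usually derived from the Alexandrov--Fenchel inequality; see \cite[Chapter 7]{Schneider}. Inequalities of this type are also known for the first Dirichlet eigenvalue \cite{BL}, the Newtonian capacity \cite{Borell} and the $1$-Riesz capacity \cite{NR}. They are the standard route to uniqueness in Minkowski problems.

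Fractional smoothness connects the functionals in \eqref{BM} and \eqref{AF}. For $s\in(0,1)$ and a star body $K$ with gauge $\|\cdot\|_K$, the \emph{anisotropic fractional perimeter} of Ludwig \cite{Ludwig} is
$$
P_s(A;K)=\int_A\int_{\R^n\setminus A}\frac{dy\,dx}{\|x-y\|_K^{n+s}}=\frac12\,\|\one_A\|_{W^{s,1}_K}.
$$
When $K$ is the Euclidean unit ball, whose volume we denote by $\omega_n$, we write $P_s(A)$. Then
$$
\lim_{s\to0+}sP_s(A)=n\omega_n|A|\qquad\text{and}\qquad\lim_{s\to1-}(1-s)P_s(A)=\omega_{n-1}S(A);
$$
cf. \cite{MS,BBM,Ludwig}.

The behaviour of fractional norms under symmetrization is well understood. The sharp fractional isoperimetric inequality is due to Almgren--Lieb \cite{AL} and Frank--Seiringer \cite{FS}, and its affine strengthening to Haddad--Ludwig \cite{HL}. Dom\'inguez, Li, Tikhonov, Yang and Yuan \cite{DLTYY} carried the affine theory over to the Besov scale. With $\Delta_hf=f(\cdot+h)-f$, they defined anisotropic moduli of smoothness and Besov norms by
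\begin{gather*}
\omega_K(f,\delta)_p^p=\frac1{\delta^n|K|}\int_{\|h\|_K<\delta}\|\Delta_hf\|_{L^p}^p\,dh,\\
\|f\|_{B^s_{p,q;K}}^q=\int_0^\infty\delta^{-sq}\omega_K(f,\delta)_p^q\,\frac{d\delta}{\delta},
\end{gather*}
and the \emph{Besov polar projection body} $\Pi^{*,s}_{p,q}f$ by
$$
\|\xi\|_{\Pi^{*,s}_{p,q}f}^{sq}=\int_0^\infty r^{-sq}\|\Delta_{r\xi}f\|_{L^p}^q\,\frac{dr}r.
$$
They proved P\'olya--Szeg\H{o} inequalities for all three, and proposed $\omega_K$ as an object of study in convex geometry. This leads to the question of how these quantities behave under Minkowski addition.

The same question arises in integral geometry. For $\xi\in\Sp$ and $y\in\xi^\perp$, let $X_A(y,\xi)$ be the length of $A\cap(y+\R\xi)$. The \emph{chord integrals} of $A$ are
$$
I_\alpha(A)=\frac1{n\omega_n}\int_{\Sp}\int_{\xi^\perp}X_A(y,\xi)^\alpha\,dy\,d\xi,\qquad\alpha>0.
$$
They are homogeneous of degree $n+\alpha-1$. Up to constants, $I_\alpha$ is the fractional perimeter $P_{1-\alpha}$ if $\alpha<1$, the volume if $\alpha=1$, and a Riesz energy if $\alpha>1$. Lutwak, Xi, Yang and Zhang \cite{LXYZ} constructed finite measures $F_\alpha(A,\cdot)$ on $\Sp$, the \emph{chord measures}, such that
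\begin{equation}\label{Var}\tag{LXYZ}
\lim_{t\to0+}\frac{I_\alpha(A+tB)-I_\alpha(A)}{t}=\int_{\Sp}H_B\,dF_\alpha(A,\cdot),
\end{equation}
where $H_B$ is the support function of $B$. They also solved the existence part of the \emph{chord Minkowski problem}: a finite Borel measure on $\Sp$ equals $F_\alpha(A,\cdot)$ for some $A$ if and only if it has barycenter zero and is not concentrated on a closed hemisphere. Uniqueness was not settled there. It is classical for $\alpha=1$ and $\alpha=n+1$, where $I_\alpha$ is a multiple of a power of the volume. The anisotropic fractional version of the problem was studied by Cai \cite{Cai}.

\subsection{Main results}

We establish the Brunn--Minkowski inequalities that lie between \eqref{BM} and \eqref{AF}, and the uniqueness theorem that goes with them.

\subsubsection{\textbf{The case $0<s<1$.}}

Two difficulties stand in the way. First, $P_s(A)$ is an integral of the quantities $|A|-|A\cap(A+h)|$. Both terms have a concavity property by \eqref{BM}, but they enter with opposite signs. Second, $P_s$ is an average over directions of functionals that separately satisfy the desired inequality, but concavity of the $(n-s)$-th root is not preserved under sums. The following theorem appears to be new even for the Euclidean kernel.

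\begin{thm}\label{ThmFrac}
Let $s\in(0,1)$ and let $K$ be a star body. For all convex bodies $A,B\subset\R^n$,
$$
P_s(A+B;K)^{\frac1{n-s}}\ge P_s(A;K)^{\frac1{n-s}}+P_s(B;K)^{\frac1{n-s}}.
$$
Equality holds if and only if $A$ and $B$ are homothetic.
\end{thm}

No symmetry or smoothness is assumed, and $K$ need not be convex.

\subsubsection{\textbf{A simultaneous inequality for differences.}}

Put
$$
D_h(A)=|A\setminus(A+h)|=\frac12\|\Delta_h\one_A\|_{L^p}^p,\qquad h\in\R^n,\quad 1\le p<\infty.
$$
Theorem \ref{ThmFrac} comes from an inequality that involves no kernel. Its essential feature is that $\lambda$ does not depend on $h$.

\begin{thm}\label{ThmPoint}
Let $A,B\subset\R^n$ be convex bodies.
\begin{enumerate}
\item[\rm(i)] For all $a,b>0$ there is $\lambda\in(0,1)$ such that
\begin{equation}\label{Point1}
D_{(a+b)h}(A+B)\ge\frac{D_{ah}(A)}{(1-\lambda)^{n-1}}+\frac{D_{bh}(B)}{\lambda^{n-1}},\qquad\forall h\in\R^n.
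\end{equation}
\item[\rm(ii)] There is $\lambda\in(0,1)$ such that
\begin{equation}\label{Point2}
D_h(A+B)\ge(1-\lambda)\,D_h\Big(\frac A{1-\lambda}\Big)+\lambda\,D_h\Big(\frac B\lambda\Big),\qquad\forall h\in\R^n.
\end{equation}
\end{enumerate}
\end{thm}

\subsubsection{\textbf{Moduli of smoothness and arbitrary kernels.}}

For a nonnegative Borel measure $\nu$ on $\R^n\setminus\{0\}$ with $\int\min\{1,|h|\}\,d\nu(h)<\infty$, let
$$
P_\nu(A)=\int D_h(A)\,d\nu(h),\qquad \mathcal E_\nu(f)=\int\|\Delta_hf\|_{L^1}\,d\nu(h).
$$
Thus $P_\nu$ is the general translation invariant nonlocal perimeter. The moduli $\omega_K(\one_A,\delta)_p^p$ and $\omega_K(f,\delta)_1$ are examples of $P_\nu(A)$ and $\mathcal E_\nu(f)$, respectively.

\begin{thm}\label{ThmNu}
Let $\nu$ be as above and let $t\in(0,1)$.
\begin{enumerate}
\item[\rm(i)] For all convex bodies $A,B\subset\R^n$,
$$
P_\nu((1-t)A+tB)^{\frac1n}\ge(1-t)P_\nu(A)^{\frac1n}+tP_\nu(B)^{\frac1n}.
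$$
\item[\rm(ii)] Let $f_0,f_1,f$ be upper semicontinuous log-concave functions with finite positive integrals. If $f((1-t)x+ty)\ge f_0(x)^{1-t}f_1(y)^t$ for all $x,y$, then
$$
\mathcal E_\nu(f)\ge\mathcal E_\nu(f_0)^{1-t}\,\mathcal E_\nu(f_1)^t.
$$
\end{enumerate}
\end{thm}

The exponent $1/n$ is optimal in this generality, since $D_h(A)=|A|$ for $|h|>\operatorname{diam}A$. The local counterpart of (ii) is due to Bobkov--Colesanti--Fragal\`a \cite{BCF} and Milman--Rotem \cite{MR}.

\subsubsection{\textbf{Besov norms and Besov polar projection bodies.}}

The indicator function of a convex body has finite $B^s_{p,q;K}$ norm, $q<\infty$, exactly when $sp<1$.

\begin{thm}\label{ThmBesov}
Let $1\le q\le p<\infty$ and $0<s<1/p$, and let $K$ be a star body. Let $N$ be either of the functionals
$$
N(A)=\|\one_A\|^p_{B^s_{p,q;K}},\qquad N(A)=\big|\Pi^{*,s}_{p,q}\one_A\big|^{-\frac{sp}n}.
$$
Then, for all convex bodies $A,B\subset\R^n$,
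$$
N(A+B)^{\frac1{n-sp}}\ge N(A)^{\frac1{n-sp}}+N(B)^{\frac1{n-sp}},
$$
with equality if and only if $A$ and $B$ are homothetic.
\end{thm}

Our argument does not cover $q>p$.

\subsubsection{\textbf{Uniqueness in the chord Minkowski problem.}}

Together with the existence theorem of \cite{LXYZ}, the next result completes the solution of the chord Minkowski problem for $0<\alpha\le n+2$. This range contains all fractional perimeters and all Riesz energies with decreasing kernel.

\begin{thm}\label{ThmChord}
Let $0<\alpha\le n+2$ and let $A,B\subset\R^n$ be convex bodies. Then
\begin{equation}\label{ChordBM}
I_\alpha(A+B)^{\frac1{n+\alpha-1}}\ge I_\alpha(A)^{\frac1{n+\alpha-1}}+I_\alpha(B)^{\frac1{n+\alpha-1}},
\end{equation}
with equality if and only if $A$ and $B$ are homothetic. Moreover, if $F_\alpha(A,\cdot)=F_\alpha(B,\cdot)$, then $B$ is a translate of $A$.
\end{thm}

The same uniqueness statement holds for the first variation of $P_s(\cdot\,;K)$; see Proposition \ref{PropUnique}.

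\begin{rem}
Some upper bound on $\alpha$ is needed in \eqref{ChordBM}. Indeed, $I_\alpha(A)^{1/(n+\alpha-1)}\to\operatorname{diam}A$ as $\alpha\to\infty$, and the diameter is strictly subadditive for thin neighbourhoods of two orthogonal segments. We do not determine the largest admissible $\alpha$.
\end{rem}

Table \ref{Table} shows how the results fit between the classical inequalities.

\begin{table}[H]
\centering
\begin{tabular}{c|c|c|c}
 & $s\to0$ & $0<s<1$ & $s\to1$\\\hline
functional & $|A|$ & $P_s(A)$ & $S(A)$\\
concavity exponent & $1/n$ & $1/(n-s)$ & $1/(n-1)$\\
inequality & \eqref{BM} & Theorem \ref{ThmFrac} & \eqref{AF}\\
relevant $h$ in \eqref{Point2} & $|h|\to\infty$ & all $h$ & $|h|\to0$
\end{tabular}
\vspace{2mm}
\caption{Classical and fractional Brunn--Minkowski inequalities.}\label{Table}
\end{table}

\subsubsection{\textbf{On the method.}}

The proof of Theorem \ref{ThmPoint} has three steps. In the plane, Bonnesen's inequality gives an explicit $\lambda$. In $\R^n$, any \emph{two} increments lie in a plane, so slicing produces a $\lambda$ that serves both. Finally, the admissible $\lambda$ for a given increment form an interval, and compact intervals that meet pairwise have a common point. A similar passage from pairs to families was used for real-rooted polynomials by Chudnovsky and Seymour \cite{CS}. We use \eqref{BM}, but not the Alexandrov--Fenchel inequality.

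The range $\alpha>1$ of Theorem \ref{ThmChord} needs a separate and shorter argument. For $1<\alpha<n+1$ it is a deduction from a theorem of Cordero-Erausquin and Rotem \cite{CR}. See \cite{SZ} for the related inequality for dual quermassintegrals and \cite{CE} for functional forms of that theorem.

\section{Background}

\subsection{Convex bodies and star bodies}

A \emph{star body} is a set $K=\{x:\|x\|_K\le1\}$, where $\|\cdot\|_K$ is continuous, positively homogeneous of degree one, and positive off the origin. Its volume is $|K|=\frac1n\int_{\Sp}\|\xi\|_K^{-n}\,d\xi$.

Given convex bodies $A_0,A_1$, we always write $A_t=(1-t)A_0+tA_1$ for $t\in[0,1]$. By \eqref{BM}, if $0<t<1$ then
\begin{equation}\label{BMmult}
|A_t|\ge|A_0|^{1-t}|A_1|^t,
\end{equation}
with equality if and only if $A_1$ is a translate of $A_0$.

\subsection{Bonnesen's inequality}

For convex bodies $A,B\subset\R^2$, the mixed area is defined by $|A+B|=|A|+2V(A,B)+|B|$. Let $\tau_-$ be the largest $\tau$ such that $B$ contains a translate of $\tau A$. Let $\tau_+$ be the smallest $\tau$ such that $B$ is contained in a translate of $\tau A$. Then $0<\tau_-\le\tau_+$ and
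\begin{equation}\label{Bonnesen}
\tau^2|A|-2\tau V(A,B)+|B|\le0\qquad\text{for }\tau\in[\tau_-,\tau_+].
\end{equation}
See \cite{Flanders} or \cite[Section 4]{BLYZ}.

\subsection{Two one-dimensional inequalities}

For $d>1$ and $x,y>0$, differentiation gives
\begin{equation}\label{Min}
\min_{0<\lambda<1}\big[(1-\lambda)^{1-d}x+\lambda^{1-d}y\big]=\big(x^{1/d}+y^{1/d}\big)^d.
\end{equation}
The only minimizer is $\lambda=y^{1/d}/(x^{1/d}+y^{1/d})$.

Next, let $t\in(0,1)$ and let $\phi,\phi_0,\phi_1\ge0$ be measurable on $(0,\infty)$, with $\phi(u_0^{1-t}u_1^t)\ge\phi_0(u_0)^{1-t}\phi_1(u_1)^t$ for all $u_0,u_1$. The Pr\'ekopa--Leindler inequality in the variable $\log u$ gives
\begin{equation}\label{PL}
\int_0^\infty\phi\ge\Big(\int_0^\infty\phi_0\Big)^{1-t}\Big(\int_0^\infty\phi_1\Big)^t.
\end{equation}

\section{Differences of indicator functions}

\subsection{Basic properties}

Fix $\xi\in\Sp$ and write $X_A(y)=X_A(y,\xi)$. If $J\subset\R$ is an interval of length $X$ and $r>0$, then $J\setminus(J+r)$ has length $\min\{X,r\}$. Hence, for a convex body $A$,
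\begin{equation}\label{Slice}
D_{r\xi}(A)=\int_{\xi^\perp}\min\{X_A(y),r\}\,dy=\int_0^r\big|\{X_A\ge\rho\}\big|_{n-1}\,d\rho,
\end{equation}
where $|\cdot|_{n-1}$ is the Lebesgue measure on $\xi^\perp$. In particular, $D_h$ is \emph{monotone under inclusion of convex bodies}. It is also translation invariant, jointly continuous in $(h,A)$, and satisfies
\begin{equation}\label{Scale}
D_{\tau h}(\tau A)=\tau^nD_h(A),\qquad\tau>0.
\end{equation}
Comparison with an inscribed and a circumscribed ball shows that $D_h(A)$ lies between two positive multiples of $\min\{1,|h|\}$.

Given convex bodies $A_0,A_1$, define for $t\in[0,1]$ and $\rho>0$
\begin{equation}\label{Defw}
m(t)=\max X_{A_t},\qquad w(t,\rho)=\big|\{X_{A_t}\ge\rho\}\big|_{n-1}.
\end{equation}
The function $w(t,\cdot)$ is nonincreasing and left continuous. It is positive for $\rho<m(t)$, vanishes for $\rho>m(t)$, and has integral $|A_t|$.

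\begin{lem}\label{Lemw}
The function $m$ is continuous and concave, and $w^{1/(n-1)}$ is concave on $\{(t,\rho):0\le t\le1,\ 0<\rho\le m(t)\}$.
\end{lem}

\begin{proof}
The number $m(t)$ is the radial function of the convex body $A_t-A_t$ at $\xi$, so $m$ is continuous. The set $\{X_A\ge\rho\}$ is the projection of $A\cap(A+\rho\xi)$ onto $\xi^\perp$. If $0<\rho_i\le m(t_i)$ for $i=0,1$ and $(t,\rho)=(1-\theta)(t_0,\rho_0)+\theta(t_1,\rho_1)$ with $\theta\in[0,1]$, then
$$
A_t\cap(A_t+\rho\xi)\supset(1-\theta)\big[A_{t_0}\cap(A_{t_0}+\rho_0\xi)\big]+\theta\big[A_{t_1}\cap(A_{t_1}+\rho_1\xi)\big].
$$
The right-hand side is nonempty, which gives the concavity of $m$. Projecting onto $\xi^\perp$ and applying the Brunn--Minkowski inequality there gives the last assertion.
\end{proof}

\subsection{The planar case}

When $n=2$, the function $w$ itself is concave. This has the following consequence.

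\begin{lem}\label{LemConc}
Let $A_0,A_1\subset\R^2$ be convex bodies such that $t\mapsto|A_t|$ is concave. Let $r_0,r_1>0$ and $r_t=(1-t)r_0+tr_1$. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] $r_0=r_1$;
\item[\rm(b)] $r_0<r_1$ and $A_0$ contains a translate of $A_1$;
\item[\rm(c)] $r_0>r_1$ and $A_1$ contains a translate of $A_0$.
\end{enumerate}
Then $\varphi(t)=D_{r_t\xi}(A_t)$ is concave on $[0,1]$ for every unit vector $\xi$.
\end{lem}

\begin{proof}
By Lemma \ref{Lemw}, $U=\{t\in(0,1):r_t<m(t)\}$ is an open interval, possibly empty. By \eqref{Slice},
$$
\varphi(t)=r_t\,\ell(t),\qquad\text{where}\quad\ell(t)=\int_0^1w(t,ur_t)\,du,
$$
and $\ell$ is concave on $U$ by the same lemma. In case (b) we may assume that $A_1\subset A_0$. Then $A_t$ decreases and $r_t$ increases with $t$, so $\ell$ is nonincreasing. Likewise, $\ell$ is nondecreasing in case (c). In all three cases,
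$$
\varphi''=2(r_1-r_0)\ell'+r_t\ell''\le0
$$
in the sense of distributions on $U$. Thus $\varphi$ is concave on $U$.

By \eqref{Slice}, $\varphi(t)\le|A_t|$ for all $t$, with equality on $(0,1)\setminus U$. At a point of $(0,1)\setminus U$, the tangent line of the concave function $|A_t|$ therefore touches $\varphi$ from above. Consequently, every point of $(0,1)$ has a neighbourhood on which $\varphi$ admits an affine majorant that agrees with $\varphi$ at that point.

A continuous function with this property is concave. Otherwise, after subtracting an affine function, $\varphi$ would vanish at the endpoints of some subinterval and have a negative minimum on it. At the largest point where this minimum is attained, the affine majorant has a local minimum, so it is constant. Then $\varphi$ is constant near that point, a contradiction.
\end{proof}

\begin{prop}\label{PropPlane}
Theorem \ref{ThmPoint}{\rm(i)} holds for $n=2$.
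\end{prop}

\begin{proof}
Let $\tau$ be the point of $[\tau_-,\tau_+]$ nearest to $b/a$, and put
$$
\lambda=\frac\tau{1+\tau},\qquad A_0=\frac A{1-\lambda}=(1+\tau)A,\qquad A_1=\frac B\lambda=\frac{1+\tau}\tau B.
$$
Then $A_\lambda=A+B$. By \eqref{Bonnesen},
$$
\frac12\frac{d^2}{dt^2}|A_t|=\frac{(1+\tau)^2}{\tau^2}\big(\tau^2|A|-2\tau V(A,B)+|B|\big)\le0.
$$
Given $h\ne0$, let $\xi=h/|h|$, $r_0=a|h|/(1-\lambda)$ and $r_1=b|h|/\lambda$. Then $r_\lambda=(a+b)|h|$ and $r_1/r_0=b/(a\tau)$.

If $b/a\in[\tau_-,\tau_+]$, condition (a) of Lemma \ref{LemConc} holds. If $b/a>\tau_+$, then $\tau=\tau_+$ and (b) holds. If $b/a<\tau_-$, then $\tau=\tau_-$ and (c) holds. The lemma and \eqref{Scale} now give
$$
D_{(a+b)h}(A+B)=\varphi(\lambda)\ge(1-\lambda)\varphi(0)+\lambda\varphi(1)=\frac{D_{ah}(A)}{1-\lambda}+\frac{D_{bh}(B)}\lambda.
$$
The choice of $\lambda$ did not involve $h$.
\end{proof}

\section{Proofs of Theorems \ref{ThmPoint} and \ref{ThmNu}}

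Fix convex bodies $A,B\subset\R^n$ and $a,b>0$, and write
$$
x(h)=D_{ah}(A),\qquad y(h)=D_{bh}(B),\qquad z(h)=D_{(a+b)h}(A+B).
$$

\subsection{Two increments}

\begin{lem}\label{LemTwo}
For all $h_1,h_2\in\R^n\setminus\{0\}$ and $c_1,c_2>0$,
$$
\Big(\sum_{i=1}^2c_iz(h_i)\Big)^{\frac1n}\ge\Big(\sum_{i=1}^2c_ix(h_i)\Big)^{\frac1n}+\Big(\sum_{i=1}^2c_iy(h_i)\Big)^{\frac1n}.
$$
\end{lem}

\begin{proof}
For $n=2$ this follows from Proposition \ref{PropPlane} and \eqref{Min}. Let $n\ge3$ and let $E$ be a two-dimensional subspace containing $h_1$ and $h_2$. For a convex body $C$, let $\Omega_C$ be the interior in $E^\perp$ of the projection of $C$ onto $E^\perp$. If $v\in\Omega_C$, then $C^v=(C-v)\cap E$ is a convex body in $E$. Writing $D^E$ for the functional $D$ in the plane $E$, define on $\Omega_A$, $\Omega_B$ and $\Omega_{A+B}$, respectively,
\begin{gather*}
f_A(v)=\sum_ic_iD^E_{ah_i}(A^v),\qquad f_B(v)=\sum_ic_iD^E_{bh_i}(B^v),\\
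f_{A+B}(v)=\sum_ic_iD^E_{(a+b)h_i}\big((A+B)^v\big).
\end{gather*}
Since $h_1,h_2\in E$, Fubini's theorem shows that the integrals of these functions are the three sums in the statement.

Let $v\in\Omega_A$ and $v'\in\Omega_B$. Then $v+v'\in\Omega_{A+B}$ and $(A+B)^{v+v'}\supset A^v+B^{v'}$. The monotonicity of $D^E$ and the case $n=2$ yield
$$
f_{A+B}(v+v')^{1/2}\ge f_A(v)^{1/2}+f_B(v')^{1/2}.
$$
For $C=A,B,A+B$, consider the Borel set
$$
T_C=\big\{(v,u)\in\Omega_C\times\R^2:u\in[0,f_C(v)^{1/2}]^2\big\}.
$$
Its $n$-dimensional volume is $\int f_C$. The last inequality says that $T_{A+B}\supset T_A+T_B$, so the Brunn--Minkowski inequality for Borel sets completes the proof.
\end{proof}

\subsection{From two increments to all increments}

\begin{proof}[Proof of Theorem \ref{ThmPoint}]
(i): For $h\ne0$, let
$$
G_h(\lambda)=(1-\lambda)^{1-n}x(h)+\lambda^{1-n}y(h)-z(h),\qquad0<\lambda<1.
$$
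This function is smooth and convex, and tends to $+\infty$ at both endpoints. By \eqref{Min} and Lemma \ref{LemTwo},
\begin{equation}\label{Pair}
\min_{0<\lambda<1}\big[c_1G_{h_1}(\lambda)+c_2G_{h_2}(\lambda)\big]\le0
\end{equation}
for all $h_1,h_2\ne0$ and $c_1,c_2>0$. Taking $h_1=h_2=h$, we see that $\Lambda_h=\{G_h\le0\}$ is a nonempty compact subinterval of $(0,1)$.

We claim that any two of these intervals meet. Suppose instead that $\max\Lambda_{h_1}<\lambda_0<\min\Lambda_{h_2}$. Then $G_{h_1}(\lambda_0)$ and $G_{h_2}(\lambda_0)$ are positive, and convexity gives
$$
G_{h_1}'(\lambda_0)>0>G_{h_2}'(\lambda_0).
$$
Take $c_1=-G_{h_2}'(\lambda_0)$ and $c_2=G_{h_1}'(\lambda_0)$. The convex function $c_1G_{h_1}+c_2G_{h_2}$ then has a critical point at $\lambda_0$ and is positive there. This contradicts \eqref{Pair} and proves the claim.

It follows that $\sup_h\min\Lambda_h\le\inf_h\max\Lambda_h$. Any $\lambda$ between these two numbers lies in every $\Lambda_h$, which is \eqref{Point1}.

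(ii): For $b\in(0,1)$, let $\Lambda(b)$ be the set of all $\lambda$ that satisfy \eqref{Point1} with $a=1-b$. By the proof of (i), it is a nonempty compact interval. Taking $|h|$ large, we see that $\Lambda(b)$ is contained in the compact interval
$$
J=\big\{\lambda\in(0,1):(1-\lambda)^{1-n}|A|+\lambda^{1-n}|B|\le|A+B|\big\},
$$
which does not depend on $b$. Since $D_h$ is continuous in $h$, the set $\{(b,\lambda)\in J\times J:\lambda\in\Lambda(b)\}$ is closed. By Kakutani's fixed point theorem, there is $\lambda\in J$ with $\lambda\in\Lambda(\lambda)$, that is,
$$
D_h(A+B)\ge(1-\lambda)^{1-n}D_{(1-\lambda)h}(A)+\lambda^{1-n}D_{\lambda h}(B),\qquad\forall h\in\R^n.
$$
By \eqref{Scale}, this is \eqref{Point2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmNu}]
(i): Apply \eqref{Point1} to the bodies $(1-t)A$ and $tB$, with $a=1-t$ and $b=t$. Integrating against $\nu$ and using \eqref{Scale}, we obtain
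$$
P_\nu((1-t)A+tB)\ge(1-\lambda)^{1-n}(1-t)^nP_\nu(A)+\lambda^{1-n}t^nP_\nu(B).
$$
The assertion follows from \eqref{Min}.

(ii): The layer-cake formula gives $\mathcal E_\nu(f)=2\int_0^\infty P_\nu(\{f\ge u\})\,du$, and likewise for $f_0,f_1$. If $0<u_i<\max f_i$, then the sets $\{f_i\ge u_i\}$ and $\{f\ge u_0^{1-t}u_1^t\}$ are convex bodies, and
$$
\{f\ge u_0^{1-t}u_1^t\}\supset(1-t)\{f_0\ge u_0\}+t\{f_1\ge u_1\}.
$$
By monotonicity, part (i) and the arithmetic--geometric mean inequality, \eqref{PL} applies to $\phi(u)=P_\nu(\{f\ge u\})$ and $\phi_i(u)=P_\nu(\{f_i\ge u\})\one_{(0,\max f_i)}(u)$.
\end{proof}

\section{Proofs of Theorems \ref{ThmFrac} and \ref{ThmBesov}}

\subsection{Admissible functionals: definition and examples}

Let $\mathcal D$ be the convex cone of continuous functions on $\R^n$ that lie between two positive multiples of $\min\{1,|h|\}$. For a convex body $A$, the function $D(A):h\mapsto D_h(A)$ belongs to $\mathcal D$.

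\begin{defn}
A functional $N$ on convex bodies is \emph{admissible of degree $d>1$} if $N(\tau A)=\tau^dN(A)$ for $\tau>0$ and $N(A)=\Phi(D(A))$, where $\Phi:\mathcal D\to(0,\infty)$ is concave and strictly increasing. The last condition means that $\Phi(u)<\Phi(v)$ whenever $u\le v$ and $u\ne v$.
\end{defn}

\begin{lem}\label{LemAdm}
The functional $P_s(\cdot\,;K)$ is admissible of degree $n-s$. The two functionals of Theorem \ref{ThmBesov} are admissible of degree $n-sp$.
\end{lem}

\begin{proof}
They correspond, in this order, to
\begin{align*}
\Phi_1(u)&=\int_{\R^n}u(h)\|h\|_K^{-n-s}\,dh,\\
\Phi_2(u)&=\bigg(\int_0^\infty\delta^{-sq}\Big(\frac2{\delta^n|K|}\int_{\|h\|_K<\delta}u(h)\,dh\Big)^{\frac qp}\frac{d\delta}\delta\bigg)^{\frac pq},\\
\Phi_3(u)&=\bigg(\frac1n\int_{\Sp}\Psi_\xi(u)^{-\frac n{sp}}\,d\xi\bigg)^{-\frac{sp}n},
\end{align*}
where
$$
\Psi_\xi(u)=\Big(\int_0^\infty r^{-sq}\big(2u(r\xi)\big)^{\frac qp}\frac{dr}r\Big)^{\frac pq}.
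$$
The assumptions on $s$ make these quantities finite and positive on $\mathcal D$, and $\Psi_\xi(u)$ is bounded above and below uniformly in $\xi$.

The functional $\Phi_1$ is linear. For $\gamma\le1$, $\gamma\ne0$, the map $v\mapsto(\int v^\gamma)^{1/\gamma}$ is increasing on positive functions, and it is concave by the reverse Minkowski inequality. Taking $\gamma=q/p$ and $\gamma=-n/(sp)$ shows that $\Phi_2$ and $\Phi_3$ are concave. If $u\le v$ and $u\ne v$, then $u<v$ on a nonempty open set, so each $\Phi_j$ is strictly increasing. The degrees follow from \eqref{Scale}, and they exceed one because $n\ge2$.
\end{proof}

\subsection{The inequality and its equality cases}

We need the following fact for the equality cases.

\begin{lem}\label{LemSign}
Let $w_0,w_1$ be positive functions on $(0,m)$ such that
$$
F(t,\rho)=\log\big((1-t)w_0(\rho)+tw_1(\rho)\big)
$$
is concave on $[0,1]\times(0,m)$. Then $w_1-w_0$ is everywhere positive, everywhere negative, or identically zero.
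\end{lem}

\begin{proof}
The functions $w_0,w_1$ are log-concave. Hence they are locally Lipschitz and have second order Taylor expansions at almost every $\rho$. Put
$$
\psi=\frac{2(w_1-w_0)}{w_0+w_1},\qquad\kappa(\rho)=-\partial_\rho^2F(1/2,\rho).
$$
Then $\psi$ is locally Lipschitz. Since $F(1/2,\cdot)$ is concave, $\kappa$ is nonnegative and locally integrable.

For almost every $\rho$, the function $F$ has a second order expansion at $(1/2,\rho)$, with $F_{tt}=-\psi^2$, $F_{t\rho}=\psi'$ and $F_{\rho\rho}=-\kappa$. This Hessian is negative semidefinite, so $|\psi'|\le\sqrt\kappa\,|\psi|$ almost everywhere. By Gronwall's lemma, $\psi$ vanishes identically if it vanishes at one point.
\end{proof}

In view of Lemma \ref{LemAdm}, the next result contains Theorems \ref{ThmFrac} and \ref{ThmBesov}.

\begin{thm}\label{ThmAdm}
If $N$ is admissible of degree $d$, then
\begin{equation}\label{NBM}
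N(A+B)^{1/d}\ge N(A)^{1/d}+N(B)^{1/d}
\end{equation}
for all convex bodies $A,B$, with equality if and only if they are homothetic.
\end{thm}

\begin{proof}
Take $\lambda$ from Theorem \ref{ThmPoint}(ii). Monotonicity, concavity, homogeneity and \eqref{Min} give
\begin{equation}\label{Chain}
\begin{aligned}
N(A+B)&\ge\Phi\Big((1-\lambda)D\Big(\frac A{1-\lambda}\Big)+\lambda D\Big(\frac B\lambda\Big)\Big)\\
&\ge(1-\lambda)^{1-d}N(A)+\lambda^{1-d}N(B)\\
&\ge\big(N(A)^{1/d}+N(B)^{1/d}\big)^d.
\end{aligned}
\end{equation}
This proves \eqref{NBM}. Homothetic bodies give equality, by homogeneity and translation invariance.

Assume now that equality holds, and put $A_0=A/N(A)^{1/d}$ and $A_1=B/N(B)^{1/d}$. By \eqref{NBM}, the function $t\mapsto N(A_t)^{1/d}$ is concave. It equals one at both endpoints and at an interior point, so it is constant.

Fix $t\in(0,1)$ and apply \eqref{Chain} to the bodies $(1-t)A_0$ and $tA_1$. All three inequalities must be equalities. The third forces $\lambda=t$, because the minimizer in \eqref{Min} is unique. Since $\Phi$ is strictly increasing, the first then gives
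\begin{equation}\label{Affine}
D_h(A_t)=(1-t)D_h(A_0)+tD_h(A_1),\qquad\forall h\in\R^n,\ t\in[0,1].
\end{equation}

Fix $\xi\in\Sp$ and use the notation \eqref{Defw}. Setting $h=r\xi$ in \eqref{Affine} and taking left derivatives in $r$, we get from \eqref{Slice}
$$
w(t,\rho)=(1-t)w(0,\rho)+t\,w(1,\rho),\qquad\rho>0.
$$
Hence $m(t)=\max\{m(0),m(1)\}$ for $0<t<1$, and by continuity $m$ is constant on $[0,1]$. By Lemma \ref{Lemw}, $\log w$ is concave on $[0,1]\times(0,m)$. Lemma \ref{LemSign} shows that $w(1,\cdot)-w(0,\cdot)$ has constant sign on $(0,m)$. This is the sign of its integral $|A_1|-|A_0|$, so it does not depend on $\xi$.

If $|A_1|>|A_0|$, then \eqref{Slice} gives $D_h(A_1)>D_h(A_0)$ for all $h\ne0$. This contradicts $N(A_1)=N(A_0)$. The opposite inequality is excluded in the same way, so $|A_0|=|A_1|$. Taking $|h|$ large in \eqref{Affine}, we find that $|A_t|$ is constant. By the equality case of \eqref{BMmult}, $A_1$ is a translate of $A_0$.
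\end{proof}

\section{Proof of Theorem \ref{ThmChord}}

\subsection{The case $0<\alpha\le1$}

For $s\in(0,1)$ and $X\ge0$,
$$
\int_0^\infty\min\{X,r\}\,r^{-1-s}\,dr=\frac{X^{1-s}}{s(1-s)}.
$$
Polar coordinates and \eqref{Slice} therefore give $P_s=\frac{n\omega_n}{s(1-s)}I_{1-s}$. For $\alpha<1$, inequality \eqref{ChordBM} and its equality cases thus follow from Theorem \ref{ThmFrac}. The case $\alpha=1$ is \eqref{BM}.

\subsection{The case $1<\alpha\le n+2$}

Let $\beta=\alpha-n-1\in(-n,1]$, $d\mu(h)=|h|^\beta\,dh$, and $g_A(h)=|A\cap(A+h)|$. Since $g_A(r\xi)=\int_{\xi^\perp}(X_A(y,\xi)-r)_+\,dy$, polar coordinates give
\begin{equation}\label{Riesz}
I_\alpha(A)=\frac{\alpha(\alpha-1)}{n\omega_n}\int_{\R^n}g_A\,d\mu.
\end{equation}

We use the following theorem of Cordero-Erausquin and Rotem \cite{CR}. Let $W:[0,\infty)\to\R$ be increasing and such that $x\mapsto W(e^x)$ is convex, and let $d\mu_W(h)=e^{-W(|h|)}\,dh$. Then
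\begin{equation}\label{CR}\tag{CR}
\mu_W(L_t)^{1/n}\ge(1-t)\mu_W(L_0)^{1/n}+t\,\mu_W(L_1)^{1/n}
\end{equation}
for all origin-symmetric convex bodies $L_0,L_1$ and all $t\in[0,1]$.

\begin{lem}\label{LemMu}
For origin-symmetric convex bodies $L_0,L_1$ and $t\in(0,1)$,
$$
\mu(L_t)\ge\mu(L_0)^{1-t}\mu(L_1)^t.
$$
\end{lem}

\begin{proof}
If $\beta<0$, apply \eqref{CR} with $W(r)=-\frac\beta2\log(\varepsilon^2+r^2)$ and let $\varepsilon\to0+$. The case $\beta=0$ is \eqref{BMmult}.

Let $0<\beta\le1$, and suppose first that $|L_0|=|L_1|$, so that $|L_t|\ge|L_0|$. Fix $\xi\in\Sp$. For $0<u<|L_t|/2$, define $x_t(u)>0$ by
$$
\big|\{h\in L_t:h\cdot\xi\ge x_t(u)\}\big|=u.
$$
For $u<|L_0|/2$, the Minkowski combination of the caps of $L_0$ and $L_1$ defined in this way has volume at least $u$, by \eqref{BMmult}. Hence $x_t(u)\ge(1-t)x_0(u)+tx_1(u)$. By symmetry and the concavity of $x\mapsto x^\beta$,
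\begin{align*}
\int_{L_t}|h\cdot\xi|^\beta\,dh&=2\int_0^{|L_t|/2}x_t(u)^\beta\,du\\
&\ge(1-t)\int_{L_0}|h\cdot\xi|^\beta\,dh+t\int_{L_1}|h\cdot\xi|^\beta\,dh.
\end{align*}
Integration over $\xi$ gives $\mu(L_t)\ge(1-t)\mu(L_0)+t\mu(L_1)$.

For arbitrary origin-symmetric convex bodies $L,M$, choose $\lambda$ so that $L/(1-\lambda)$ and $M/\lambda$ have equal volume. With $d=n+\beta$, the inequality just proved and \eqref{Min} give
$$
\mu(L+M)\ge(1-\lambda)^{1-d}\mu(L)+\lambda^{1-d}\mu(M)\ge\big(\mu(L)^{1/d}+\mu(M)^{1/d}\big)^d.
$$
Take $L=(1-t)L_0$ and $M=tL_1$, and apply the arithmetic--geometric mean inequality.
\end{proof}

Let $A_0,A_1$ be convex bodies and $t\in(0,1)$. The inclusion
$$
A_t\cap\big(A_t+(1-t)h_0+th_1\big)\supset(1-t)\big[A_0\cap(A_0+h_0)\big]+t\big[A_1\cap(A_1+h_1)\big]
$$
and \eqref{BMmult} imply
$$
g_{A_t}\big((1-t)h_0+th_1\big)\ge g_{A_0}(h_0)^{1-t}g_{A_1}(h_1)^t.
$$
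In particular, each $g_A$ is log-concave. It is also even and continuous, with maximum $|A|$ at the origin. Thus $\{g_A\ge u\}$ is an origin-symmetric convex body for $0<u<|A|$. For $0<u_i<|A_i|$, Lemma \ref{LemMu} yields
$$
\mu\big(\{g_{A_t}\ge u_0^{1-t}u_1^t\}\big)\ge\mu\big(\{g_{A_0}\ge u_0\}\big)^{1-t}\mu\big(\{g_{A_1}\ge u_1\}\big)^t.
$$
Put $v=|A_0|^{1-t}|A_1|^t\le|A_t|$. Applying \eqref{PL} to these distribution functions, restricted to $(0,v)$, $(0,|A_0|)$ and $(0,|A_1|)$, we obtain
$$
\int g_{A_t}\,d\mu\ge\int_0^v\mu\big(\{g_{A_t}\ge u\}\big)\,du\ge\Big(\int g_{A_0}\,d\mu\Big)^{1-t}\Big(\int g_{A_1}\,d\mu\Big)^t.
$$
The first inequality is strict unless $v=|A_t|$, that is, unless $A_1$ is a translate of $A_0$.

Finally, let $d=n+\alpha-1$ and take
$$
A_0=\frac A{I_\alpha(A)^{1/d}},\qquad A_1=\frac B{I_\alpha(B)^{1/d}},\qquad t=\frac{I_\alpha(B)^{1/d}}{I_\alpha(A)^{1/d}+I_\alpha(B)^{1/d}}.
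$$
By \eqref{Riesz} we get $I_\alpha(A_t)\ge1$, with equality exactly when $A_1$ is a translate of $A_0$. This is \eqref{ChordBM} together with its equality cases.

\subsection{Uniqueness}

\begin{prop}\label{PropUnique}
Let $N$ be admissible of degree $d$, or let $N=I_\alpha$ with $0<\alpha\le n+2$ and $d=n+\alpha-1$. For all convex bodies $A,B$, the limit
$$
N'(A;B)=\lim_{t\to0+}\frac{N(A+tB)-N(A)}t
$$
exists, and
\begin{equation}\label{Mink}
N'(A;B)\ge d\,N(A)^{1-1/d}N(B)^{1/d},
\end{equation}
with equality if and only if $A$ and $B$ are homothetic. If $N'(A;C)=N'(B;C)$ for all convex bodies $C$, then $B$ is a translate of $A$.
\end{prop}

\begin{proof}
We follow Minkowski's classical argument. By the inequalities already proved, $f(t)=N(A+tB)^{1/d}$ is concave on $[0,\infty)$ and $f(t)\ge f(0)+tN(B)^{1/d}$. Since $B$ lies in a translate of $cA$ for some $c>0$ and $N$ is monotone, we also have $f(t)\le(1+ct)f(0)$. Hence $f'(0+)$ is finite and at least $N(B)^{1/d}$, which is \eqref{Mink}. If equality holds, concavity gives $f(1)\le f(0)+N(B)^{1/d}$, so $A$ and $B$ are homothetic. The converse follows from homogeneity.

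Suppose that $N'(A;\cdot)=N'(B;\cdot)$. Then
$$
d\,N(B)=N'(B;B)=N'(A;B)\ge d\,N(A)^{1-1/d}N(B)^{1/d}.
$$
As $d>1$, this gives $N(B)\ge N(A)$, and by symmetry $N(A)=N(B)$. So equality holds in \eqref{Mink}, and the resulting homothety has ratio one.
\end{proof}

If $F_\alpha(A,\cdot)=F_\alpha(B,\cdot)$, then $I_\alpha'(A;\cdot)=I_\alpha'(B;\cdot)$ by \eqref{Var}. Proposition \ref{PropUnique} completes the proof of Theorem \ref{ThmChord}. \qed

\end{document}
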